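\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Bochner--Riesz means on strictly convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Bochner--Riesz means of the Dirichlet Laplacian on a smooth strictly convex domain of dimension $2\le n\le 5$ are uniformly bounded on $L^p$ under the sharp condition $\delta>n(1/p-1/2)-1/2$ in the whole Stein--Tomas range $1\le p\le 2(n+1)/(n+3)$. The spectral cluster estimates behind earlier results are false in part of this range, because of whispering gallery modes. We truncate along the spectrum of the boundary Laplacian and show that each piece stays in a boundary layer whose small volume pays for the loss in its cluster estimate.
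\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bochner--Riesz means}

Let $M$ be a compact connected Riemannian manifold of dimension $n\ge2$. Let $L\ge0$ be its Laplace--Beltrami operator, with Dirichlet conditions if $M$ has a boundary. A classical problem asks when the \emph{Bochner--Riesz means}
\[
(1-h^2L)_+^\delta,\quad h>0,
\]
are uniformly bounded on $L^p(M)$. For $1\le p\le 2$, put
\[
\delta_p=n\Big(\frac1p-\frac12\Big)-\frac12,\qquad p_n=\frac{2(n+1)}{n+3}.
\]
If $\delta_p>0$, the condition $\delta>\delta_p$ is necessary. This follows from the Euclidean case \cite{He54} by transplantation \cite{KST82}. On closed manifolds, Sogge \cite{So87} proved that it is sufficient in the \emph{Stein--Tomas range} $1\le p\le p_n$. His proof follows Fefferman's argument \cite{Fe73}, with the Fourier restriction theorem replaced by the spectral cluster estimate
\begin{equation}\label{eq:cluster}
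\|\mathbf 1_{[\lambda,\lambda+1)}(\sqrt L)\|_{2\to p'}\le C(1+\lambda)^{\delta_p},\quad \lambda\ge0.
\end{equation}
On closed manifolds, \eqref{eq:cluster} holds for $1\le p\le p_n$, see \cite{So88}.

\subsection{Closed manifolds versus manifolds with boundary}

Fefferman's argument also works in the presence of a boundary, as long as \eqref{eq:cluster} is available \cite{So02,COSY16}. Sogge \cite{So02} treated $p=1$ in this way. Smith and Sogge \cite{SS07} proved \eqref{eq:cluster} on all compact manifolds with boundary for
\begin{equation}\label{eq:SS}
p\le 8/7\ \ (n=2),\qquad p\le 5/4\ \ (n=3),\qquad p\le 4/3\ \ (n\ge4).
\end{equation}
This route cannot reach $p_n$. Grieser \cite{Gr92} observed that the whispering gallery modes of the disc violate \eqref{eq:cluster} for $p>8/7$. In dimension $n$ they do so for $p>(6n+4)/(3n+8)$, and this number is smaller than $p_n$, see \cite{SS07}. To our knowledge, it has been open whether Sogge's theorem survives this failure, even for the disc and the three-dimensional ball.

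Our approach comes from subelliptic analysis. For sub-Laplacians on M\'etivier groups, Niedorf \cite{Ni25} obtained sharp multiplier theorems from restriction type estimates that carry a loss. He truncates along the spectrum of the Laplacian on the center, and the lossy pieces turn out to live on sets that are small enough to make up for the loss. The truncation appears already in \cite{Ni22}. See also \cite{MNSS26} for Bochner--Riesz means on the Heisenberg group, where no restriction theorem is available for $p>1$.

We apply Niedorf's idea with the Laplacian of $\partial M$ in place of the central Laplacian. The main new difficulty is that this operator does not commute with $L$.

\subsection{Statement of the main results}

We call $\partial M$ \emph{strictly convex} if its second fundamental form is positive definite. Examples are given by smooth bounded convex domains in $\R^n$ with positive principal curvatures.

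\begin{theorem}\label{thm:main}
Let $M$ be a compact connected Riemannian manifold of dimension $n\ge2$ with non-empty, smooth, strictly convex boundary, and let $L$ be its Dirichlet Laplacian. Suppose that $1\le p\le\min\{p_n,3/2\}$.
\begin{enumerate}
\item If $\delta>\delta_p$, the operators $(1-h^2L)^\delta_+$, $h>0$, are uniformly bounded on $L^p(M)$ and on $L^{p'}(M)$.
\item There are constants $C,N$ such that, for all $h>0$ and $0<\sigma\le1$,
\[
\|(h^2L-1\pm i\sigma)^{-1}\|_{p\to p}\le C\sigma^{-1-\delta_p}\log^N(e/\sigma).
\]
\end{enumerate}
\end{theorem}

Since $p_n\le 3/2$ for $n\le5$, this settles the problem in the whole Stein--Tomas range in dimensions $2,3,4,5$. The bounds in \eqref{eq:SS} are replaced by $6/5$, $4/3$, $10/7$ and $3/2$, respectively. In each of these dimensions, the new range contains exponents for which \eqref{eq:cluster} is false. The condition on $\delta$ cannot be weakened.

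For $n\ge6$, we do not reach $p_n$. There the range $p\le3/2$ exceeds \eqref{eq:SS}, but whispering gallery modes are no obstruction in it, and the dispersive estimates of \cite{ILLP23} suggest another approach. The range $3/2<p\le p_n$ remains open, as does the case of a general boundary.

\subsection{Structure of the paper}

Section \ref{sec:sketch} outlines the argument. Section \ref{sec:reduction} reduces Theorem \ref{thm:main} to an estimate for functions supported in a ball, and Section \ref{sec:tangential} introduces the truncations. The restriction type estimates are proved in Section \ref{sec:restriction}, and the confinement to a boundary layer in Section \ref{sec:confinement}. The two are combined in Section \ref{sec:proof}.

\subsection{Notation}

We write $Y=\partial M$, $d$ for the distance on $M$, and $B(a,r)$ for its balls. We let $q=p'$ and $\gamma=1/2-1/q$, so that $\delta_p=n\gamma-1/2$. The assumptions $p\le p_n$ and $p\le3/2$ are equivalent to
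\begin{equation}\label{eq:numerology}
\delta_p\ge 1/q\qquad\text{and}\qquad 2\gamma\ge1/q,
\end{equation}
respectively. Given $h>0$ and $0<\sigma\le1$, we put
\[
T=h/\sigma,\qquad t=\min\{T,1\},\qquad s=\sigma+h,\qquad \ell=\log(e/\sigma).
\]
Note that $s\sim h/t$. Norms without subscript are $L^2$-norms. Implicit constants depend only on $M$, $p$ and fixed cut-off functions.

\section{Sketch of the proof}\label{sec:sketch}

This section is informal. The resolvent $(h^2L-1-i\sigma)^{-1}$ describes waves of frequency $1/h$ that travel for time $T$. We first think of $T=1$.

\subsection{The restriction type estimates}

A billiard ray that meets $Y$ at a small angle $\theta$ stays within distance $O(\theta^2)$ of $Y$ and is reflected again after time $\sim\theta$. Such rays are selected by the truncation $1+h^2\Delta_Y\sim\theta^2$, where $\theta\gtrsim h^{1/3}$ by the uncertainty principle. Between two reflections, \eqref{eq:cluster} holds without loss. Summing over $\theta^{-1}$ segments in $\ell^q$ costs a factor $\theta^{-1/q}$.

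This way of counting is due to Smith and Sogge \cite{SS07}. We derive the version we need from \eqref{eq:cluster} on closed manifolds, by cutting $M$ into dyadic layers in the spirit of \cite{KT05}.

\subsection{The gain of volume}

Fefferman's argument uses H\"older's inequality to pass from $L^q$ to $L^2$. The piece with angle $\theta$ should only see the data in a layer of volume $\theta^2$. H\"older's inequality then gains $\theta^{2\gamma}$, which beats $\theta^{-1/q}$ by \eqref{eq:numerology}.

\subsection{On long times}

For $T>1$, there is a factor $T^{\delta_p}\ge T^{1/q}$ to spare. Hence the rays must be kept in the layer until $T\sim1/\theta$, which is far beyond the reach of Gronwall's inequality. We use an operator version of the adiabatic invariant $\theta^2\,\mathrm{II}^{-2/3}$ of convex billiards, where $\mathrm{II}$ is the normal curvature in the direction of the ray. This invariant goes back to Lazutkin \cite{La73} and Melrose \cite{Me76}.

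\section{Reduction of Theorem \ref{thm:main} to a localized estimate}\label{sec:reduction}

The kernel $H_r$ of $e^{-rL}$ satisfies $0\le H_r(a,b)\lesssim r^{-n/2}e^{-cd(a,b)^2/r}$ for all $r>0$. By the Phragm\'en--Lindel\"of theorem (see \cite[Section 3.4]{Da89} and \cite{CS08}), this extends to
\begin{equation}\label{eq:heat}
|H_\zeta(a,b)|\lesssim(\re\zeta)^{-n/2}\exp\big(-c\,d(a,b)^2\re(1/\zeta)\big),\quad\re\zeta>0.
\end{equation}
Thus $\|e^{-\zeta L}\|_{q\to q}\lesssim(\cos\arg\zeta)^{-n}$, and therefore
\begin{equation}\label{eq:sector}
\|(L-z)^{-1}\|_{q\to q}\lesssim|z|^{-1}\quad\text{for }|\arg z|\ge\pi/4.
\end{equation}

For $h\le1$, it is convenient to use the norm
\[
\|v\|_{q,h}=\Big\|\,a\mapsto\Big(h^{-n}\int_{B(a,h)}|v|^2\Big)^{1/2}\Big\|_{L^q(M)}.
\]
H\"older's inequality and \eqref{eq:heat} give
\begin{equation}\label{eq:norm1}
\|e^{-h^2L}v\|_q\lesssim\|v\|_{q,h}\lesssim\min\{\|v\|_q,\ h^{-n\gamma}\|v\|\}.
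\end{equation}
If $\supp v_j\subseteq B(a_j,r)$ with $r\ge h$, and the balls $B(a_j,2r)$ have bounded overlap, then
\begin{equation}\label{eq:norm2}
\Big\|\sum_jv_j\Big\|_{q,h}\lesssim\big\|(\|v_j\|_{q,h})_j\big\|_{\ell^q}.
\end{equation}

\begin{proposition}\label{prop:reduced}
Under the assumptions of Theorem \ref{thm:main}, there is $h_0\in(0,1]$ with the following property. If $h\le h_0$, $0<\sigma\le1$, and $f\in L^q(M)$ is supported in a ball of radius $D\ge t$, then
\[
\|\sigma^2(h^2L-1-i\sigma)^{-2}f\|_{q,h}\lesssim\ell^2(D/t)^{n\gamma}\sigma^{-\delta_p}\|f\|_q.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:reduced}]
By duality and complex conjugation, it suffices to work on $L^q$ and with $z=1+i\sigma$.

\smallskip
(1) \textit{Removing the support condition.} Let $h\le h_0$. We claim that
\begin{equation}\label{eq:square}
\|(h^2L-z)^{-2}f\|_{q,h}\lesssim\ell^{2+n\gamma}\sigma^{-2-\delta_p}\|f\|_q\quad\text{for all }f\in L^q(M).
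\end{equation}
For $T\ge1$, take $D\sim1$ in Proposition \ref{prop:reduced}. Let $T<1$. The kernel of $(h^2L-z)^{-2}$ is
\[
\mathcal K=\int\zeta e^{\zeta z}H_{h^2\zeta}\,d\zeta,
\]
where we integrate over the ray in the upper half-plane with $\cos\arg\zeta=\sigma/4$. On this ray, $|e^{\zeta z}|\le e^{-\sigma|\zeta|/2}$. Hence \eqref{eq:heat} yields, for some $N_0$,
\[
|\mathcal K(a,b)|\lesssim\sigma^{-N_0}h^{-n}e^{-c\,d(a,b)/T}\quad\text{if }d(a,b)\ge h.
\]
Let $D=AT\ell$ with a large constant $A$. By Schur's test, the kernel $|\mathcal K|\mathbf 1_{d\ge D}$ defines an operator of norm $O(1)$ on $L^q$.

Write $f=\sum_jf_j$, where the $f_j$ live on disjoint subsets of balls $B(a_j,D)$ with $D/2$-separated centers. The part of $(h^2L-z)^{-2}f_j$ outside $B(a_j,2D)$ is controlled by the kernel just considered. The remaining parts are estimated by Proposition \ref{prop:reduced} and summed by \eqref{eq:norm2}. This proves \eqref{eq:square}.

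\smallskip
(2) \textit{The resolvent estimate.} Let $u=(h^2L-z)^{-1}f$. Its derivative in $\sigma$ is $i(h^2L-z)^{-2}f$. Integrating \eqref{eq:square} from $\sigma$ to $1$ and using \eqref{eq:sector} at $\sigma=1$, we get
\[
\|u\|_{q,h}\lesssim\ell^{2+n\gamma}\sigma^{-1-\delta_p}\|f\|_q.
\]
Part (2) of the theorem now follows from \eqref{eq:norm1} and the identity
\[
u=\int_0^1e^{r(z-h^2L)}f\,dr+e^ze^{-h^2L}u.
\]
For $h>h_0$, we use the same identity and $\|e^{-h^2L}u\|_q\lesssim\|u\|\lesssim\sigma^{-1}\|f\|_q$.

\smallskip
(3) \textit{The Bochner--Riesz means.} Let $\Gamma$ be the boundary of the square with vertices $1,i,-1,-i$. By Cauchy's formula,
\[
(1-h^2L)_+^\delta=\frac1{2\pi i}\int_\Gamma(1-z)^\delta(z-h^2L)^{-1}\,dz.
\]
For $z\in\Gamma$ with $|\arg z|\le\pi/4$, we apply part (2) with $h^2/\re z$ in place of $h^2$. Elsewhere we apply \eqref{eq:sector}. For every $\varepsilon>0$, the integrand then has norm $O(|1-z|^{\delta-1-\delta_p-\varepsilon})$ on $L^q$, uniformly in $h$. This is integrable if $\varepsilon<\delta-\delta_p$.
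\end{proof}

The rest of the paper proves Proposition \ref{prop:reduced}. From now on, $h$ is sufficiently small.

\section{Tangential spectral decompositions}\label{sec:tangential}

Let $x$ be the distance to $Y$. For small $x_0>0$, the set $\{x\le x_0\}$ is a collar $[0,x_0]\times Y$ with metric $dx^2+g_x$. By strict convexity, we may choose $x_0$ so that
\[
g_x^{-1}=g_0^{-1}+xb_x,\qquad b_x\ge c\,g_0^{-1}.
\]

Fix a smooth positive measure $\mu$ on $M$ that equals $dx\,dy$ on the collar, where $dy$ is the Riemannian measure of $Y$. Conjugation by the square root of $d\mathrm{vol}/d\mu$ turns $h^2L$ into $P+h^2V$ on $L^2(M,\mu)$. Here $V$ is a fixed smooth real function, $P=-h^2\Delta_\mu$ with Dirichlet conditions, and $\Delta_\mu=\operatorname{div}_\mu\nabla$. The conjugation preserves supports and changes our norms by bounded factors, so we work with $P+h^2V$ and $\mu$. On the collar,
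\begin{equation}\label{eq:P}
P=-h^2\partial_x^2+R_0+xR_1(x),\qquad R_0=-h^2\Delta_Y,\qquad R_1(x)=-h^2\operatorname{div}_Y(b_x\,d_y\,\cdot\,).
\end{equation}
As quadratic forms on $L^2(Y)$, we have $R_1(x)\sim R_0$ and $\pm\partial_xR_1(x)\lesssim R_0$.

Let $\D$ be the space of smooth functions on $M$ that vanish on $Y$. Let $\D_c$ consist of those supported in $\{x<x_0\}$. Integration by parts gives
\begin{equation}\label{eq:grad}
\|h\nabla v\|\lesssim\|v\|+\|(P-1)v\|,\quad v\in\D.
\end{equation}
The operator $\Pi=\sigma(P+h^2V-1-i\sigma)^{-1}$ is a contraction on $L^2$. It maps $C^\infty(M)$ to $\D$, and
\begin{equation}\label{eq:Pi}
(P-1-i\sigma)\Pi f=\sigma f-h^2V\Pi f.
\end{equation}
By \eqref{eq:grad}, every fixed smooth function $\phi$ therefore satisfies
\begin{equation}\label{eq:Pi2}
\|[P,\phi]\Pi f\|\lesssim h\|f\|,\qquad\|(P-1)(\phi\,\Pi f)\|\lesssim s\|f\|.
\end{equation}
We fix a smooth function $\chi=\chi(x)$ with values in $[0,1]$, supported in $\{x<x_0\}$ and equal to $1$ near $Y$.

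\subsection{Two angle operators}

Let $\Psi$ be the class of semiclassical pseudodifferential operators on the closed manifold $Y$ with symbols of order $-\infty$. We use the following facts from \cite[Chapter 14]{Zw12}.
\begin{itemize}
\item Operators in $\Psi$ are bounded on $L^2(Y)$, uniformly in $h$. They are determined modulo $h\Psi$ by their principal symbols.
\item Let $A\in\Psi$, and let $B$ be in $\Psi$ or a semiclassical differential operator, with principal symbols $a,b$. Then $AB$, $BA$ and $\frac ih[A,B]$ lie in $\Psi$, with principal symbols $ab$, $ab$ and $\{a,b\}$.
\item If $F\in C_c^\infty(\R)$, then $F(R_0)\in\Psi$, with principal symbol $F(r_0)$.
\end{itemize}
Here and below, $r_0$ and $r_1$ are the principal symbols of $R_0$ and $R_1(0)$. Operators on $Y$ act on $\D_c$ at fixed $x$, so they commute with $x$ and $\partial_x$. For such operators, $O(\cdot)$ refers to the norm on $L^2(Y)$, uniformly in $x$.

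Choose a smooth non-increasing function $\varphi$ with $\varphi(r)\ge1-r$, such that equality holds for $r\le3$ and $\varphi(r)=-3$ for large $r$. Choose also a smooth function $m>0$ on $T^*Y$ that equals $r_1^{-2/3}$ on $\{1/2\le r_0\le2\}$ and equals $1$ outside a compact set. We let
\[
Z_0=\varphi(R_0),
\]
and we let $Z_1\in\Psi-3$ be a self-adjoint operator with principal symbol $\zeta=m\varphi(r_0)$. The operator $Z_0$ will define the truncation, and $Z_1$ plays the role of the adiabatic invariant. There are $A,A'=O(1)$ with
\begin{equation}\label{eq:Z01}
Z_1=AZ_0+O(h)=Z_0A+O(h),\qquad Z_0=A'Z_1+O(h).
\end{equation}
For $w\in\D_c$, we put
\[
\E(w)=\|(P-1)w\|+\|Z_0w\|+h\|w\|.
\]
By \eqref{eq:Z01}, replacing $Z_0$ by $Z_1$ gives a comparable quantity.

\begin{lemma}\label{lem:elliptic}
For $w\in\D_c$ and $Z\in\{Z_0,Z_1\}$,
\begin{gather*}
\|xw\|\lesssim\E(w),\qquad\|h\partial_xw\|^2\lesssim\|w\|\,\E(w),\\
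\|xh\partial_xw\|\lesssim\|(P-1)w\|+\|x^{1/2}Zw\|+h\|w\|.
\end{gather*}
\end{lemma}

\begin{proof}
As forms on $L^2(Y)$,
\[
R_0+xR_1(x)-1\ge(1+cx)R_0-1\ge cx-(1+cx)Z_0.
\]
Hence, for $k=0,1,2$, integration by parts in $x$ gives
\begin{multline*}
\|x^{k/2}h\partial_xw\|^2+c\|x^{(k+1)/2}w\|^2\\
\le|\langle(P-1)w,x^kw\rangle|+|\langle(1+cx)Z_0w,x^kw\rangle|+\mathbf 1_{k=2}\,h^2\|w\|^2.
\end{multline*}
The cases $k=1$ and $k=0$ give the first two estimates. For $k=2$, the two inner products are bounded by a multiple of $(\|(P-1)w\|+\|x^{1/2}Z_0w\|)\|x^{3/2}w\|$. We absorb the last factor and use \eqref{eq:Z01}.
\end{proof}

Since $\{r_0,\zeta\}=(\{r_0,m\}/m)\zeta$, both operators $Z\in\{Z_0,Z_1\}$ satisfy
\[
[P,Z]=h\big(A_0Z+xA_1(x)+hA_2\big)\quad\text{with }A_0,A_1(x),A_2\in\Psi.
\]
Together with Lemma \ref{lem:elliptic}, this shows that
\begin{equation}\label{eq:PZ}
\|[P,Z]w\|\lesssim h\,\E(w),\qquad\|[Z,[P,Z]]w\|\lesssim h^2\E(w).
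\end{equation}

\subsection{The truncations}

For $h^{1/3}\le\theta\le1$ and $j=0,1$, let
\[
\Theta_j=\Theta_{j,\theta}=\theta^2(Z_j+i\theta^2)^{-1}.
\]
We drop the index $j$ when it does not matter. The operator $\Theta$ preserves $\D_c$, and we have $\|\Theta\|\le1$ and $\|Z\Theta\|\le\theta^2$. For any operator $X$, the resolvent identity gives
\begin{align}
[X,\Theta]&=-\theta^{-2}\Theta[X,Z]\Theta,\label{eq:comm1}\\
[X,\Theta^2]&=-2\theta^{-2}\Theta[X,Z]\Theta^2+\theta^{-4}\Theta^2[Z,[X,Z]]\Theta^2.\label{eq:comm2}
\end{align}
For $\beta\in C_c^\infty((-2,2))$, we write
\[
\beta_\theta=\beta(Z_0/\theta^2)=\beta\big((1-R_0)/\theta^2\big).
\]

\begin{lemma}\label{lem:comm}
Let $h^{1/3}\le\theta\le1$ and $v\in\D_c$. Then
\begin{equation}\label{eq:Theta}
\|(P-1)\Theta v\|\lesssim\|(P-1)v\|+h\|v\|,\qquad\E(\Theta v)\lesssim\|(P-1)v\|+\theta^2\|v\|,
\end{equation}
and the same holds with $\Theta^*$ in place of $\Theta$. Moreover,
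\begin{equation}\label{eq:beta}
\|[P,\beta_\theta]v\|\lesssim h\|\Theta_0v\|+\theta\big(\|(P-1)v\|+h\|v\|\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:comm1} and \eqref{eq:PZ},
\[
\|[P,\Theta]v\|\lesssim h\theta^{-2}\E(\Theta v)\lesssim h\theta^{-2}\|(P-1)\Theta v\|+h\|v\|.
\]
Since $h\theta^{-2}\le h^{1/3}$ is small, the first term can be absorbed, and \eqref{eq:Theta} follows. The proof for $\Theta^*$ is the same.

Next, $[P,\beta_\theta]=x[R_1(x),\beta_\theta]$. Write $\beta_\theta=\tilde\beta_\theta\Theta_0^2$ with $\tilde\beta(r)=(r+i)^2\beta(r)$. Expanding $\tilde\beta$ by the Fourier inversion formula, we get
\[
\|[R_1(x),\tilde\beta_\theta]\|\lesssim\theta^{-2}\|[R_1(x),Z_0]\|\lesssim h\theta^{-2}.
\]
With \eqref{eq:comm2}, this gives $[R_1(x),\beta_\theta]=O(h\theta^{-2})\Theta_0^2$. Thus, by Lemma \ref{lem:elliptic} and \eqref{eq:Theta},
\[
\|[P,\beta_\theta]v\|\lesssim h\theta^{-2}\|x\Theta_0^2v\|\lesssim h\theta^{-2}\big(\|(P-1)\Theta_0v\|+\theta^2\|\Theta_0v\|\big).
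\]
We conclude by using \eqref{eq:Theta} once more, together with $h\theta^{-2}\le\theta$.
\end{proof}

\section{Truncated restriction type estimates}\label{sec:restriction}

For $v\in\D$ and $h\le\epsilon\le1$, let
\[
\Q_\epsilon(v)=\epsilon^{-1/2}\|v\|+\epsilon^{1/2}h^{-1}\|(P-1)v\|.
\]

\begin{lemma}\label{lem:sogge}
Let $h\le\epsilon\le1$ and $v\in\D$. Suppose that $v$ vanishes near $Y$, or that $v\in\D_c$ is supported in $\{x\le2h/\epsilon\}$. Then $\|v\|_{q,h}\lesssim h^{-\delta_p}\Q_\epsilon(v)$.
\end{lemma}

\begin{proof}
In the first case, we extend $v$ by zero to a fixed closed manifold $\tilde M\supseteq M$. In the second case, we extend it oddly to the product manifold $\tilde M=(\R/2x_0\mathbb Z)\times Y$. In both cases, $v\in H^2(\tilde M)$. Let $\tilde L$ be the Laplacian of $\tilde M$.

In the first case, $P-h^2\tilde L$ is $h^2$ times a first order operator. In the second case, it equals $xR_1(x)$. By \eqref{eq:grad} and $H^2$-regularity for the Dirichlet problem,
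\[
\|(P-h^2\tilde L)v\|\lesssim(h/\epsilon)\big(\|v\|+\|(P-1)v\|\big).
\]
So we may replace $P$ by $h^2\tilde L$ in $\Q_\epsilon(v)$.

Let $v_j=\mathbf 1_{[j,j+1)}(\tilde L^{1/2})v$, and let $d_j$ be the distance of $[j,j+1)$ from $1/h$. Then $d_j\|v_j\|\le h^{-1}\|(h^2\tilde L-1)v_j\|$. Using \eqref{eq:cluster} on $\tilde M$ and the Cauchy--Schwarz inequality, we get
\[
\Big\|\sum_{j<2/h}v_j\Big\|_q\lesssim h^{-\delta_p}\Big(\sum_j\frac1{\epsilon^{-1}+\epsilon d_j^2}\Big)^{1/2}\Q_\epsilon(v)\lesssim h^{-\delta_p}\Q_\epsilon(v).
\]
The sum of the remaining $v_j$ has $L^2$-norm $\lesssim\|(h^2\tilde L-1)v\|\lesssim h^{1/2}\Q_\epsilon(v)$. We restrict both parts to $M$, respectively to the collar, and apply \eqref{eq:norm1}.
\end{proof}

The next lemma is a non-concentration estimate of Morawetz type. See \cite{So16} for eigenfunctions on closed manifolds.

\begin{lemma}\label{lem:morawetz}
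For $v\in\D$, $a\in M$ and $r\ge h$,
\[
\int_{B(a,r)}\big(|v|^2+|h\nabla v|^2\big)\,d\mu\lesssim r\,\Q_t(v)^2.
\]
\end{lemma}

\begin{proof}
Let $\Q_t(v)=1$ and $F=(P-1)v$. By \eqref{eq:grad}, $\|v\|+\|h\nabla v\|\lesssim t^{1/2}$ and $\|F\|\le ht^{-1/2}$. In particular, the claim holds for $r\gtrsim1$. For smooth real $\Phi$, Rellich's identity reads
\begin{multline*}
\re\int F\big(2\nabla\Phi\cdot\nabla\bar v+(\Delta_\mu\Phi)\bar v\big)\,d\mu\\
=2h^2\int\Hess\Phi(\nabla v,\nabla\bar v)\,d\mu-\frac{h^2}2\int(\Delta_\mu^2\Phi)|v|^2\,d\mu+\int_Y\partial_x\Phi\,|h\partial_xv|^2\,dy.
\end{multline*}
A fixed function $\Phi$ that equals $x$ near $Y$ shows that $\int_Y|h\partial_xv|^2\,dy\lesssim1$.

For small $r\ge h$, we now take $\Phi=(r^2+|\cdot-a|^2)^{1/2}$ in a chart from a fixed finite atlas, multiplied by a cut-off function at unit scale. With $d=d(\cdot,a)$, we have
\[
|\nabla^k\Phi|\lesssim(r+d)^{1-k}\quad(k\ge1),\qquad\Hess\Phi\ge\big(cr^{-1}\mathbf 1_{B(a,2r)}-C\big)g,
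\]
where $g$ is the metric. The left-hand side of the identity is $O(1)$, whence
\[
r^{-1}\int_{B(a,2r)}|h\nabla v|^2\lesssim1+h^2\int(r+d)^{-3}|v|^2.
\]
Let $\phi$ be a cut-off function at scale $r$ that equals $1$ on $B(a,r)$ and is supported in $B(a,2r)$. The identity
\[
\|\phi v\|^2=\|h\nabla(\phi v)\|^2-\|h|\nabla\phi|v\|^2-\re\langle F,\phi^2v\rangle
\]
shows that $r^{-1}\int_{B(a,r)}|v|^2$ obeys the same bound.

Let $S$ be the supremum of $r^{-1}\int_{B(a,r)}(|v|^2+|h\nabla v|^2)$ over $r\ge Ah$. Summing over dyadic annuli, we obtain $S\lesssim1+A^{-2}S$. For a large constant $A$, this gives $S\lesssim1$. The case $h\le r\le Ah$ follows from the case $r=Ah$.
\end{proof}

Let $\theta_*\le1$ be the smallest power of $2$ such that $\theta_*^3\ge h$ and $\theta_*^2t\ge h$. For $\theta_*\le\theta\le1$, we put $\tau=\min\{\theta,t\}$. Then
\begin{equation}\label{eq:tau}
\theta^2\tau\ge h,\qquad\text{and}\qquad\theta^2\tau<8h\ \text{ if }\theta=\theta_*.
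\end{equation}
We say that $w\in\D_c$ has \emph{tangential spectrum} in $I\subseteq\R$ if $\mathbf 1_I(1-R_0)w=w$.

\begin{proposition}[Truncated restriction type estimates]\label{prop:restriction}
Let $w\in\D_c$ and $\theta_*\le\theta\le1$.
\begin{itemize}
\item[(i)] Suppose that $w$ has tangential spectrum in $[\theta^2/4,2\theta^2]$, or that $\theta=\theta_*$ and $w$ has tangential spectrum in $[-2\theta^2,2\theta^2]$. Let $\tilde w=\theta^{-2}(1-R_0)w$. Then
\[
\|w\|_{q,h}\lesssim\ell\,h^{-\delta_p}(t/\tau)^{1/q}\big(\Q_t(w)+\Q_t(\tilde w)\big).
\]
\item[(ii)] If $w$ has tangential spectrum in $(-\infty,-\theta_*^2]$, then $\|w\|_{q,h}\lesssim h^{-\delta_p}\Q_t(w)$.
\end{itemize}
\end{proposition}

\begin{proof}
We begin with (i) and normalize $\Q_t(w)+\Q_t(\tilde w)=1$. Then $\|w\|\le t^{1/2}$ and $\|(P-1)w\|\le ht^{-1/2}$. By \eqref{eq:P} and \eqref{eq:tau},
\[
\|h\partial_xw\|^2\le\|w\|\,\|(P-1)w\|+2\theta^2\|w\|^2\lesssim\theta^2t.
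\]
Hence the function
\[
e(x)=\|w(x)\|_{L^2(Y)}^2+\theta^{-2}\|h\partial_xw(x)\|_{L^2(Y)}^2
\]
satisfies $\int e\,dx\lesssim t$. Since $R_0\le3$ on the tangential spectrum of $w$, we also have $\|h\nabla w(x)\|^2_{L^2(Y)}\lesssim e(x)$.

\smallskip
(1) \textit{The mass of a thin layer.} We claim that
\begin{equation}\label{eq:layer}
\int_0^{2\rho}e(x)\,dx\lesssim\frac{\rho\,t}{\theta\tau}\quad\text{for }\rho\ge h/\theta.
\end{equation}
We may assume that $\rho<c\theta\tau$ with a small constant $c<1/8$. Then $\theta\ne\theta_*$ by \eqref{eq:tau}. Consider
\[
E(x)=\|h\partial_xw(x)\|_{L^2(Y)}^2+\big\langle(1-R_0-xR_1(x))w(x),w(x)\big\rangle_{L^2(Y)}.
\]
This function vanishes at $x_0$, and
\[
E'=-2\re\langle(P-1)w,\partial_xw\rangle_{L^2(Y)}-\langle(\partial_x(xR_1))w,w\rangle_{L^2(Y)}.
\]
Thus $|E|\lesssim h^{-1}\|(P-1)w\|\,\|h\partial_xw\|+\|w\|^2\lesssim\theta+t$. For $x\le2c\theta^2$, the condition on the tangential spectrum gives $E(x)\gtrsim\theta^2e(x)$. Since $(\theta+t)\tau\le2\theta t$, this proves \eqref{eq:layer}.

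\smallskip
(2) \textit{Decomposition into boxes.} Let $\psi_0$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\rho_k=2^kh/\theta$, and choose $K\ge0$ with $\rho_K\le\theta\tau<2\rho_K$. We have $2^K\le t/h\le1/\sigma$. So the partition of unity
\[
\psi_0(x/\rho_0),\qquad\psi_0(x/\rho_k)-\psi_0(2x/\rho_k)\ \ (1\le k\le K),\qquad1-\psi_0(x/\rho_K)
\]
has $O(\ell)$ members. Fix one member $\psi$, and let $\rho$ be the number $\rho_k$ that occurs in it. Put $\epsilon=\rho/\theta$, so that $h/\theta^2\le\epsilon\le\tau$.

Let $(\phi_j)_j$ be a smooth partition of unity on $M$ at scale $\epsilon$, and let $\Omega_j=\supp(\psi\phi_j)$. Since $h/\theta\le\rho\le\epsilon$,
\[
\epsilon h^{-1}\big|[P,\psi\phi_j]w\big|\lesssim\big(\theta^{-1}|h\partial_xw|+|h\nabla w|+|w|\big)\mathbf 1_{\Omega_j}.
\]
Lemma \ref{lem:sogge} applies to $\psi\phi_jw$. For the first member of the partition, this is because $2h/\theta\le2\theta^2=2h/\epsilon$. We obtain $\|\psi\phi_jw\|_{q,h}^2\lesssim h^{-2\delta_p}a_j$, where
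\[
a_j=\frac1\epsilon\int_{\Omega_j}\big(|w|^2+|h\nabla w|^2+\theta^{-2}|h\partial_xw|^2\big)+\frac\epsilon{h^2}\int_{\Omega_j}|(P-1)w|^2.
\]

\smallskip
(3) \textit{Summing over the boxes.} We have
\[
\sum_ja_j\lesssim\frac1\epsilon\int_{\supp\psi}e(x)\,dx+\frac\epsilon t\lesssim\frac t\tau.
\]
For the last member of the partition, this holds because $\epsilon\sim\tau$. For the others, it follows from \eqref{eq:layer}.

Next we show that $a_j\lesssim1$. By Lemma \ref{lem:morawetz}, only the term with $h\partial_xw$ needs attention. Let $\phi$ be a cut-off function at scale $\epsilon$ that equals $1$ on $\supp\phi_j$. We pair the equation
\[
\big(-h^2\partial_x^2+xR_1(x)\big)w=(P-1)w+\theta^2\tilde w
\]
with $\phi^2w$. Using $R_1(x)\ge0$, and Lemma \ref{lem:morawetz} for $w$ and $\tilde w$, we get
\begin{align*}
\|h\partial_x(\phi w)\|^2&\lesssim\|\phi w\|\big(\|(P-1)w\|+\theta^2\|\phi\tilde w\|\big)+\|h|\nabla\phi|w\|^2\\
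&\lesssim\epsilon^{1/2}ht^{-1/2}+\theta^2\epsilon+h^2/\epsilon.
\end{align*}
This is $O(\theta^2\epsilon)$, because $h\le\theta^2\epsilon$ and $h\le\theta^2t$. Hence $a_j\lesssim1$, and \eqref{eq:norm2} yields
\[
\|\psi w\|_{q,h}\lesssim h^{-\delta_p}\Big(\sum_ja_j\Big)^{1/q}\Big(\sup_ja_j\Big)^\gamma\lesssim h^{-\delta_p}(t/\tau)^{1/q}.
\]
Summing over $\psi$ proves (i).

\smallskip
(4) \textit{The elliptic part.} In (ii), let $\theta=\theta_*$. Then
\[
\|h\partial_xw\|^2+\theta^2\|w\|^2\le\|w\|\,\|(P-1)w\|,
\]
so $\|w\|+\theta^{-1}\|h\partial_xw\|\lesssim\theta^{-2}\|(P-1)w\|$. Let $\epsilon=h/\theta^2\le t$, and let $\psi$ be $\psi_0(x/\rho_0)$ or $1-\psi_0(x/\rho_0)$. Only $x$-derivatives occur in $[P,\psi]$, whence
\[
\Q_\epsilon(\psi w)\lesssim\epsilon^{-1/2}\big(\|w\|+\theta^{-1}\|h\partial_xw\|\big)+\epsilon^{1/2}h^{-1}\|(P-1)w\|\lesssim\Q_t(w).
\]
Now (ii) follows from Lemma \ref{lem:sogge}.
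\end{proof}

\section{A confinement estimate}\label{sec:confinement}

In this section, $Z=Z_1$ and $\Theta=\Theta_{1,\theta}$. We put
\[
\omega_\theta=1+x/\theta^2,\qquad\kappa_\theta=\theta\max\{T,1/T\}.
\]
The following estimate says that, up to a small error, the part of $\Pi f$ with angle at most $\theta$ is produced by the part of $f$ in the layer $x\lesssim\theta^2$.

\begin{proposition}\label{prop:confinement}
For $h^{1/3}\le\theta\le1$ and $f\in L^2(M)$,
\[
\|\Theta^2\chi\Pi f\|\lesssim\min\big\{\|\Theta^2\chi f\|,\ \|\omega_\theta^{-1}f\|\big\}+\kappa_\theta^{1/2}\|f\|.
\]
\end{proposition}

The proof rests on a cancellation. Under the bounds of the next lemma, \eqref{eq:PZ} only gives $\|[P,Z]w\|\lesssim h\theta^2$. When $s\sim h$, the lemma gains a further factor $\theta$. This is where the exponent $-2/3$ in the definition of $Z_1$ is used.

\begin{lemma}\label{lem:virial}
Let $h^{1/3}\le\theta\le1$. Suppose that $w\in\D_c$ satisfies
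\begin{equation}\label{eq:bounds}
\|w\|\le1,\quad\|(P-1)w\|\lesssim s,\quad\|Zw\|+\|xw\|\lesssim\theta^2,\quad\|xh\partial_xw\|\lesssim\theta^3+s,
\end{equation}
and that $w'\in\D_c$ satisfies the same bounds. Then
\[
|\langle[P,Z]w,w'\rangle|\lesssim s(\theta^3+s).
\]
\end{lemma}

\begin{proof}
Near $\{r_0=1\}$, we have $\zeta=r_1^{-2/3}(1-r_0)$. So there is $k\in C_c^\infty(T^*Y)$, equal to $\frac13r_1^{-5/3}\{r_0,r_1\}$ near this set, such that
\begin{equation}\label{eq:brackets}
\{r_0,\zeta\}=-2k(1-r_0),\qquad\{r_1,\zeta\}=3kr_1\qquad\text{near }\{r_0=1\}.
\end{equation}
Let $K\in\Psi$ have principal symbol $k$. By \eqref{eq:P},
\[
[P,x\partial_x]=2(P-1)+2(1-R_0)-3xR_1(x)-x^2(\partial_xR_1)(x).
\]
Expanding $R_1(x)$ at $x=0$, we obtain
\[
\frac ih[P,Z]+K[P,x\partial_x]=2K(P-1)+E_0+xE_1+x^2O(1)+O(h),
\]
where $E_0,E_1\in\Psi$ have principal symbols $\{r_0,\zeta\}+2k(1-r_0)$ and $\{r_1,\zeta\}-3kr_1$.

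By \eqref{eq:brackets}, both symbols vanish near the zero set of $\zeta$. Hence $E_0=ZE_0'Z+O(h)$ and $E_1=ZE_1'+O(h)$ with $E_0',E_1'\in\Psi$. Using \eqref{eq:bounds} for $w$ and $w'$, we get
\[
|\langle[P,Z]w,w'\rangle|\lesssim h(s+\theta^4+h)+|\langle K[P,xh\partial_x]w,w'\rangle|.
\]
Finally, we write
\[
K[P,xh\partial_x]=[P-1,Kxh\partial_x]-[P,K]xh\partial_x.
\]
Since $[P,K]=O(h)$, the second term contributes $O(h(\theta^3+s))$. The operator $Kxh\partial_x$ preserves $\D_c$, so we may integrate by parts in the first term. Its contribution is at most a constant times
\[
\|xh\partial_xw\|\,\|(P-1)w'\|+\|(P-1)w\|\big(\|xh\partial_xw'\|+h\|w'\|\big)\lesssim s(\theta^3+s).
\]
As $h\le s$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:confinement}]
We may assume that $f$ is smooth, $\|f\|=1$, and $\kappa=\kappa_\theta\le1$. From $h\le\theta^3$ and $s=h(1+1/T)=\sigma(1+T)$, we get
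\begin{equation}\label{eq:kappa}
s\le2\kappa\theta^2,\qquad h\theta\le\sigma\kappa,\qquad\theta^{-2}s(\theta^3+s)\le\sigma\theta(1+T)(2+1/T)\lesssim\sigma\kappa.
\end{equation}
Let $u=\Pi f$, $v=\chi u$, $w=\Theta^2v$ and $w'=\Theta^*w$.

\smallskip
(1) \textit{The functions $w$ and $w'$ satisfy \eqref{eq:bounds}.} We have $\|(P-1)v\|\lesssim s\lesssim\theta^2$ by \eqref{eq:Pi2}. So the first three bounds follow from \eqref{eq:Theta} and Lemma \ref{lem:elliptic}. These two results also give $\|x\Theta v\|\lesssim\theta^2$. Thus
\[
\|x^{1/2}Zw'\|\le\|x^{1/2}Zw\|\le\theta^2\|x^{1/2}\Theta v\|\lesssim\theta^3,
\]
and the last bound in \eqref{eq:bounds} follows from Lemma \ref{lem:elliptic}.

\smallskip
(2) \textit{The energy identity.} By \eqref{eq:Pi},
\[
(P-1-i\sigma)w=\sigma\Theta^2\chi f+\Theta^2\big([P,\chi]u-h^2Vv\big)+[P,\Theta^2]v.
\]
We pair this with $w$ and take imaginary parts. Since $[P,\chi]u$ is supported where $x\sim1$, the middle term contributes $O(h\|xw\|+h^2)=O(h\theta^2)$. By \eqref{eq:comm2}, \eqref{eq:PZ} and Lemma \ref{lem:virial},
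\begin{align*}
|\langle[P,\Theta^2]v,w\rangle|&\le2\theta^{-2}|\langle[P,Z]w,w'\rangle|+\theta^{-4}\|[Z,[P,Z]]w\|\\
&\lesssim\theta^{-2}s(\theta^3+s)+h^2\theta^{-2}.
\end{align*}
By \eqref{eq:kappa}, all these terms are $O(\sigma\kappa)$. Dividing by $\sigma$, we arrive at
\begin{equation}\label{eq:energy}
\|w\|^2\lesssim|\langle\Theta^2\chi f,w\rangle|+\kappa.
\end{equation}

\smallskip
(3) \textit{The source term.} The inner product in \eqref{eq:energy} is at most $\|\Theta^2\chi f\|\,\|w\|$. It also equals $\langle\chi f,\Theta^*w'\rangle$. By Lemma \ref{lem:elliptic} and \eqref{eq:Theta}, $\|x\Theta^*w'\|\lesssim s+\theta^2\|w\|$. Therefore
\[
|\langle\Theta^2\chi f,w\rangle|\le\|\omega_\theta^{-1}f\|\,\|\omega_\theta\Theta^*w'\|\lesssim\|\omega_\theta^{-1}f\|\,\|w\|+\kappa.
\]
Inserting either bound into \eqref{eq:energy} completes the proof.
\end{proof}

\section{Proof of the reduction of Theorem \ref{thm:main}}\label{sec:proof}

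\begin{proof}[Proof of Proposition \ref{prop:reduced}]
We have to estimate $u=\Pi^2f$. Let $u_1=\Pi f$ and $v=\chi u$. Below, $\theta$ runs over the powers of $2$ in $[\theta_*,1]$. Since $\theta_*^2\ge h/t\ge\sigma$, there are $O(\ell)$ of them, and $s\lesssim\theta^2$ for each. Put
\[
N_\theta=\|\Theta_{0,\theta}\chi u\|+\|\Theta_{0,\theta}\chi u_1\|+\theta\|f\|.
\]

\smallskip
(1) \textit{The truncations are approximate eigenfunctions.} For now, let $f$ be smooth. We claim that every $\beta\in C_c^\infty((-2,2))$ satisfies
\begin{equation}\label{eq:quasimode}
\Q_t(\beta_\theta v)\lesssim_\beta t^{-1/2}N_\theta.
\end{equation}
Clearly $\|\beta_\theta F\|\lesssim\|\Theta_0F\|$ for all $F$. Since $s\sim h/t$, it remains to show that $\|(P-1)\beta_\theta v\|\lesssim sN_\theta$. By \eqref{eq:Pi},
\[
(P-1)\beta_\theta v=\sigma\beta_\theta\chi(u_1+iu)-h^2\beta_\theta Vv+[P,\beta_\theta]v+\beta_\theta[P,\chi]u.
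\]
The first two terms are $O(sN_\theta)$, and so is the third, by \eqref{eq:beta} and \eqref{eq:Pi2}.

For the last term, let $\tilde v=\tilde\chi u$, where $\tilde\chi(x)$ is a cut-off function in the collar that equals $1$ on $\supp\chi$. Then
\[
\beta_\theta[P,\chi]u=-2h\chi'\,h\partial_x\beta_\theta\tilde v-h^2\chi''\beta_\theta\tilde v.
\]
Lemma \ref{lem:elliptic} and \eqref{eq:Theta} give $\|h\partial_x\Theta_0\tilde v\|\lesssim\theta\|f\|$. So this term is $O(h\theta\|f\|)$, which proves \eqref{eq:quasimode}.

\smallskip
(2) \textit{Truncation along the spectrum of the boundary Laplacian.} Choose $b\in C_c^\infty((-2,2))$ with $b=1$ on $[-1,1]$. Let $w_\theta=\beta_\theta v$, where
\[
\beta=b\ \text{ if }\theta=\theta_*,\qquad\beta(r)=(b(r)-b(4r))\mathbf 1_{r>0}\ \text{ if }\theta>\theta_*.
\]
Since $1-R_0\le1$, the remainder $w_-=v-\sum_\theta w_\theta$ has tangential spectrum in $(-\infty,-\theta_*^2]$. By \eqref{eq:Pi2} and \eqref{eq:quasimode},
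\[
\Q_t((1-\chi)u)+\Q_t(w_-)\lesssim\ell\,t^{-1/2}\|f\|.
\]
We apply Lemma \ref{lem:sogge} to $(1-\chi)u$ and Proposition \ref{prop:restriction}(ii) to $w_-$. To each $w_\theta$ we apply Proposition \ref{prop:restriction}(i), using \eqref{eq:quasimode} for $\beta(r)$ and $r\beta(r)$. This gives
\begin{equation}\label{eq:sum}
\|u\|_{q,h}\lesssim\ell\,h^{-\delta_p}t^{-1/2}\Big(\|f\|+\sum_\theta\max\{1,t/\theta\}^{1/q}N_\theta\Big).
\end{equation}
By continuity, \eqref{eq:sum} holds for all $f\in L^2(M)$.

\smallskip
(3) \textit{The gain of volume.} Now let $f$ be supported in a ball of radius $D\ge t$, with $\|f\|_q=1$. The integral of $\omega_\theta^{-1/\gamma}$ over this ball is $O(\theta^2D^{n-1})$, because $1/\gamma\ge2$. H\"older's inequality therefore yields
\[
\|f\|\lesssim D^{n\gamma},\qquad\|\omega_\theta^{-1}f\|\lesssim D^{n\gamma}(\theta^2/t)^\gamma.
\]
We apply Proposition \ref{prop:confinement} to $f$ with the second term in the minimum, and then to $u_1$ with the first. This gives, for every $\theta$,
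\[
\|\Theta_{1,\theta}^2\chi u_1\|+\|\Theta_{1,\theta}^2\chi u\|\lesssim D^{n\gamma}\big((\theta^2/t)^\gamma+\kappa_\theta^{1/2}\big).
\]
By \eqref{eq:Z01}, the operator $\Theta_{0,\theta}\Theta_{1,\theta}^{-1}$ is uniformly bounded. Since $Z_1=O(1)$, the spectral theorem then shows that
\[
\|\Theta_{0,\theta}F\|\lesssim\|\Theta_{1,\theta}F\|\lesssim\sum_{\theta\le\theta'\le1}(\theta/\theta')^2\|\Theta_{1,\theta'}^2F\|,
\]
where $\theta'$ runs over powers of $2$. As $2\gamma\le1$, the resulting geometric series converge. Together with the trivial bound $N_\theta\lesssim\|f\|$, we obtain
\begin{equation}\label{eq:N}
N_\theta\lesssim D^{n\gamma}\min\big\{1,\ (\theta^2/t)^\gamma+\kappa_\theta^{1/2}\big\}.
\end{equation}

\smallskip
(4) \textit{Conclusion.} If $\theta\ge t$, the corresponding summand in \eqref{eq:sum} is $O(D^{n\gamma})$. Let $\theta<t$. We have $\theta^2/t\le(\theta/t)^2$ and $\kappa_\theta=(\theta/t)\max\{T,1\}$. Since $q\ge2$, \eqref{eq:N} implies
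\[
(t/\theta)^{1/q}N_\theta\lesssim D^{n\gamma}\big((\theta/t)^{2\gamma-1/q}+\max\{T,1\}^{1/q}\big)\lesssim D^{n\gamma}\max\{T,1\}^{\delta_p}.
\]
In the last step, we used both inequalities in \eqref{eq:numerology}. Finally, $t\max\{T,1\}=T=h/\sigma$, and so \eqref{eq:sum} becomes
\[
\|u\|_{q,h}\lesssim\ell^2(D/t)^{n\gamma}(t/h)^{\delta_p}\max\{T,1\}^{\delta_p}=\ell^2(D/t)^{n\gamma}\sigma^{-\delta_p}.
\]
This proves Proposition \ref{prop:reduced}, and with it Theorem \ref{thm:main}.
\end{proof}

\end{document}
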